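\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ent}[1]{h_{top}(#1)}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}

\title{Topological Entropy of $C^1$ Maps on Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Shub's entropy conjecture fails in dimension three, the lowest dimension in which it can fail: for every integer $d\geq2$ and every $\eps>0$, some $C^1$ self-map of $S^2\times S^1$ multiplies the second homology by $d$ and has topological entropy less than $\eps$.
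\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relation between the topological entropy $\ent{f}$ of a $C^1$ self-map $f$ of a closed manifold $M$ and the action of $f$ on homology, in the lowest dimension where that relation has been undecided.

Let $\spr(f_*)$ denote the spectral radius of $f_*$ on $H_*(M;\R)$. Shub's \textbf{entropy conjecture} \cite{Shub,ShubICM} asserts that every $C^1$ map $f:M\to M$ satisfies
\begin{equation}\label{eqn:main}
	\ent{f}\geq\log\spr(f_*).
\end{equation}

Manning \cite{Manning} proved that the entropy of any continuous map is at least the logarithm of its spectral radius on $H_1(M;\R)$. Misiurewicz and Przytycki \cite{MisPrzy} proved that $\ent{f}\geq\log|\deg f|$ for $C^1$ maps of orientable manifolds. Together these give \eqref{eqn:main} on surfaces. The estimate also holds for all $C^\infty$ maps \cite{Yomdin}, for continuous maps of infra-nilmanifolds \cite{MarPrzy}, and for $C^1$ diffeomorphisms away from homoclinic tangencies \cite{LVY}.

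A recent preprint of OpenAI \cite{OpenAI} shows that the conjecture is false in general. The example there is a zero-entropy $C^1$ map of $S^1\times(S^2)^{q+1}$, a manifold of dimension at least five, whose additional spheres serve to store information. In dimension three only $H_2$ is in question. For a homeomorphism, duality reduces this case to Manning's theorem, but for a non-invertible map there is no such reduction. We settle this case.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected, orientable three-manifold containing a smoothly embedded non-separating sphere $\Sigma$, for example $M=S^2\times S^1$. For every integer $d\geq2$ and every $\eps>0$ there is a $C^1$ map $f:M\to M$ with
$$f_*[\Sigma]=d\,[\Sigma]\neq0\ \text{ in }H_2(M;\R)\qquad\text{and}\qquad\ent{f}<\eps.$$
\end{theorem}

We start from a smooth map with a horseshoe on $d$ symbols, whose stable set is a Cantor set of vertical lines. In three dimensions an arc can avoid such a set, so pieces of the horseshoe that read different words can be threaded on one thin tube. We modify the map so that it carries each tube onto the next, and then shrink the tubes by a change of coordinates. Orbits reading different words now pass through the same small boxes. Repeating this with longer and longer words gives smooth maps which converge in the $C^1$ topology. In the limit the letters can no longer be observed, but only the places where a sequence is cut into words.

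In \S\ref{sec:towers} we give general conditions under which such a limit has small entropy. In \S\ref{sec:markers} we describe how sequences are cut. The tubes are built in \S\ref{sec:tubes} and shrunk in \S\ref{sec:compression}, and \S\ref{sec:finite} deals with the orbits that do not stay in them. The proof of Theorem \ref{thm:main} is assembled in \S\ref{sec:main}.

Several of the ingredients have a history. Producing exponential complexity at an exponentially small amplitude, later restored by expansion, is the mechanism of the finite-smoothness examples in \cite{Mis,Yomdin} and of \cite{OpenAI}. Limits of conjugates, and the shrinking of tubes, go back to Anosov and Katok \cite{AK} and to Bing \cite{Bing}. Our markers are a form of Krieger's \cite{Krieger}, chosen by a local minimum rule like those used in string algorithms \cite{KK}. From ergodic theory we use the variational principle \cite{Walters} and two other results. The first is Abramov's formula \cite{Abramov}: the entropy of a tower over an ergodic system is the entropy of the base divided by the mean height. The second is Ruelle's inequality \cite{Ruelle}: the entropy of an ergodic measure of a $C^1$ map is at most the sum of its positive Lyapunov exponents.

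We do not know whether the entropy in Theorem \ref{thm:main} can be made zero, or whether $f$ can be made $C^{1+\alpha}$. The dimension, however, cannot be lowered.

\begin{corollary}\label{cor:dimension}
Let $n\geq1$. The estimate \eqref{eqn:main} holds for all $C^1$ self-maps of all closed connected $n$-manifolds if and only if $n\leq2$.
\end{corollary}

\begin{proof}
For $n\leq2$ the only possible nonzero real homology groups are $H_0$, $H_1$ and, on an orientable surface, $H_2$; so \cite{Manning,MisPrzy} apply. For $n=3$ take $\eps=\log d$ in Theorem \ref{thm:main}. For $n>3$ take the product of that map with the identity of $S^{n-3}$.
\end{proof}

\section{Entropy via Towers}\label{sec:towers}

In this section $M$ is a closed Riemannian manifold of any dimension.

A \textbf{tower} for a map $F:M\to M$ is a finite sequence $Q_0,\dots,Q_{n-1}$ of compact sets, its \textbf{floors}, with $F(Q_l)=Q_{l+1}$ for $l<n-1$. The last floor is the \textbf{top}. A \textbf{castle} is a finite family of towers whose floors are pairwise disjoint.

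\begin{definition}\label{dfn:nested}
A \textbf{nested sequence} consists of smooth maps $F_j:M\to M$ and castles $\cC_j$ for $F_j$, $j\geq0$, such that
\begin{enumerate}
	\item every floor of $\cC_{j+1}$ lies in a floor of $\cC_j$, and every top in a top;
	\item $F_{j+1}=F_j$ outside the tops of $\cC_j$.
\end{enumerate}
\end{definition}

Let $X_j$ be the union of the floors of $\cC_j$, and $X_\infty=\bigcap_jX_j$. A point $p\notin X_\infty$ has \textbf{finite depth}. For such a point $F_j(p)$ is eventually constant, and we call this value $F(p)$.

For $J>j$, the successive floors of a tower of $\cC_J$ lie in a sequence of floors of $\cC_j$. Let $\mathcal N_j(n)$ be the number of words of length $n$ which occur in these sequences, over all towers and all $J>j$. The \textbf{name entropy} of the nested sequence is
$$\sup_j\limsup_{n\to\infty}\frac1n\log^+\mathcal N_j(n).$$

\begin{definition}\label{dfn:compression}
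A \textbf{compression} of a nested sequence is a sequence of diffeomorphisms $H_j$ of $M$ such that
\begin{enumerate}
	\item $H_{j+1}=H_j$ outside $X_j$, and $H_{j+1}(Q)=H_j(Q)$ for each floor $Q$ of $\cC_j$;
	\item the diameters of the sets $H_j(Q)$, $Q$ a floor of $\cC_j$, tend uniformly to zero;
	\item the maps $f_j=H_jF_jH_j^{-1}$ converge in the $C^1$ topology to a map $f$;
	\item the supremum of $\|Df_j\|$ over the $H_{j+1}$-images of the tops of $\cC_{j+1}$ tends to zero.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:criterion}
Suppose a nested sequence has a compression with limit $f$, and that
\begin{enumerate}
	\item its name entropy is at most $h$;
	\item every ergodic $F$-invariant probability measure on $M\setminus X_\infty$ has entropy at most $h$.
\end{enumerate}
Then $\ent{f}\leq h$.
\end{theorem}

\begin{proof}
Put $Y_j=H_j(X_j)$ and $Y_\infty=\bigcap_jY_j$. If $J\geq j$, then $H_J(Q)=H_j(Q)$ for each floor $Q$ of $\cC_j$, and $F_J=F_j$ on $Q$ unless $Q$ is a top. Hence the $Y_j$ decrease, and
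\begin{equation}\label{eqn:climb}
	f(H_jQ_l)\subset H_jQ_{l+1}
\end{equation}
for consecutive floors of any tower of $\cC_j$.

Let $\mu$ be an ergodic measure for $f$ with positive entropy. By the variational principle it suffices to show that $h_\mu(f)\leq h$. We have $\mu\{Df=0\}=0$, since otherwise $Df^n$ would vanish for large $n$ at almost every point, contrary to Ruelle's inequality.

Suppose first that $\mu(Y_\infty)>0$. For $p\in Y_\infty$ let $\ell_j(p)$ be the number of floors of $\cC_j$ above the one containing $H_j^{-1}(p)$. If this sequence is bounded, it takes some value $\ell$ infinitely often, and then $Df(f^\ell p)=0$ by \eqref{eqn:climb} and conditions (3) and (4) of Definition \ref{dfn:compression}. So the set $Y^*$ of points of $Y_\infty$ where it is unbounded has positive measure. By \eqref{eqn:climb}, $Y^*$ is forward invariant, and therefore $\mu(Y^*)=1$.

Let $\mathcal P_j$ be the partition of $Y^*$ by the $H_j$-images of the floors of $\cC_j$. Every finite orbit segment in $Y^*$ climbs a single tower of $\cC_J$ for some $J>j$, so at most $\mathcal N_j(n)$ itineraries of length $n$ occur for $\mathcal P_j$. These partitions increase and their diameters tend to zero. Thus $h_\mu(f)=\lim_jh_\mu(f,\mathcal P_j)\leq h$.

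Now suppose that $\mu(Y_\infty)=0$. The maps $H_j$ stabilize to a homeomorphism $H:M\setminus X_\infty\to M\setminus Y_\infty$. For almost every $p$ there is $j$ with $p,f(p)\notin Y_j$. For large $J$ we then have $f_J(p)\notin Y_j$, and so
$$H_j^{-1}f_J(p)=H_J^{-1}f_J(p)=F(H^{-1}p).$$
Letting $J\to\infty$ gives $H^{-1}f(p)=F(H^{-1}p)$. Hence $(f,\mu)$ is isomorphic to one of the systems in hypothesis (2).
\end{proof}

\section{Markers}\label{sec:markers}

Let $\cA=\{1,\dots,d\}$, and let $\sigma$ be the shift on the space $\Omega$ of sequences $\omega_0\omega_1\dots$ of letters of $\cA$. We need a way of cutting sequences into words which depends on few letters, and in which cuttings begun at different times soon agree.

\begin{lemma}\label{lem:marker}
For each integer $S\geq1$ there is a set $\cM\subset\Omega$, determined by the first $4S$ letters, such that
\begin{enumerate}
	\item if $\sigma^p\omega,\sigma^q\omega\in\cM$ and $p\neq q$, then $|p-q|>S$;
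	\item every ergodic $\sigma$-invariant probability measure giving $\cM$ measure zero is carried by a periodic orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega[p]=\omega_p\dots\omega_{p+2S-1}$, and order these words lexicographically. Let $\cM$ consist of those $\omega$ with $\omega[S]<\omega[p]$ for $0\leq p<S$ and $\omega[S]\leq\omega[p]$ for $S<p\leq2S$. A failure of (1) with $p<q$ would give $\omega[p+S]\leq\omega[q+S]<\omega[p+S]$.

For (2), let $u$ be the least word of length $2S$ with positive measure. In almost every $\omega$ the word $u$ occurs infinitely often, no smaller word of that length occurs, and no shift of $\omega$ lies in $\cM$. So every occurrence of $u$ at a position $p\geq S$ is preceded by another at distance at most $S$. In particular the least period $q$ of $u$ is at most $S$. Consecutive occurrences overlap in at least $S\geq q$ letters, so $\sigma^S\omega$ has period $q$.
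\end{proof}

Fix a power $N\geq2$ of $2$, to be chosen large at the end, and put
$$N_j=10^{j-1}N,\quad \bar n_j=3N_j,\quad L_j=14N_j\quad(j\geq1);\qquad \bar n_0=1,\quad L_0=0.$$
Note that $2\bar n_j\leq N_{j+1}$. We now define sets $\Omega_j\subset\Omega$ and integer functions $1\leq n_j\leq\bar n_j$ on them, such that $T_j\omega=\sigma^{n_j(\omega)}\omega$ maps $\Omega_j$ into itself. The \textbf{cut times of level} $j$ of $\omega\in\Omega_j$ are
$$t_0=0,\qquad t_{i+1}=t_i+n_j(T_j^i\omega).$$

Let $\Omega_0=\Omega$ and $n_0=1$. Given level $j$, write $N'=N_{j+1}$ and take $\cM$ from Lemma \ref{lem:marker} with $S=2N'$. A \textbf{marker} of $\omega$ (for the step from $j$ to $j+1$) is a time $p\geq0$ with $\sigma^p\omega\in\cM$. Let $p(\omega)\leq\infty$ be the first marker, and set
$$\Omega_{j+1}=\{\omega\in\Omega_j: p(\omega)\geq N'\}.$$
For $\omega\in\Omega_{j+1}$, let $n_{j+1}(\omega)=t_m$ be
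\begin{itemize}
	\item the first cut time of level $j$ with $t_m>p(\omega)$, if $p(\omega)<2N'+\bar n_j$;
	\item the first cut time of level $j$ with $t_m\geq N'$, otherwise.
\end{itemize}
We call $\omega\in\Omega_j$ \textbf{synchronizing} if $p(\omega)<n_j(\omega)$.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}
	\item $N_{j+1}\leq n_{j+1}\leq3N_{j+1}$, and $T_{j+1}(\Omega_{j+1})\subset\Omega_{j+1}$. Also $2\leq m\leq m_*$, where $m_*=3N$ if $j=0$ and $m_*=30$ if $j\geq1$.
	\item If $\omega\in\Omega_{j+1}$ and $i<m-1$, then $T_j^i\omega$ is not synchronizing.
	\item If $\omega\in\Omega_j$ is synchronizing or has no markers, then $T_j\omega\in\Omega_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case of the definition, $N'<t_m\leq p(\omega)+\bar n_j\leq3N'$, and the second marker exceeds $p(\omega)+2N'\geq t_m+N'$. In the second case, $N'\leq t_m<N'+\bar n_j$ and $p(\omega)\geq t_m+N'$. This gives (1). In both cases there is no marker before $t_{m-1}$, which gives (2). If $\omega$ is synchronizing, its second marker exceeds $2N'\geq n_j(\omega)+N'$, which gives (3).
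\end{proof}

The \textbf{type} $\tau_j(\omega)$ of $\omega\in\Omega_j$ is defined by taking $\tau_0(\cdot)$ constant and
$$\tau_{j+1}(\omega)=\bigl(\tau_j(\omega),\tau_j(T_j\omega),\dots,\tau_j(T_j^m\omega)\bigr).$$
The \textbf{gate type} of $\omega$ is the pair $(\tau_j(\omega),\tau_j(T_j\omega))$. Only types and gate types that actually occur are considered. The type $\tau$ of $\omega$ determines $n_j(\omega)$, which we denote by $n(\tau)$. If $(\tau,\tau^+)$ is a gate type of level $j+1$, the first entry of $\tau^+$ is the last entry of $\tau$.

By induction, membership in $\Omega_j$ and the type depend only on the first $11N_j$ letters when $j\geq1$. So the gate type depends only on the first $L_j$ letters. We let $\cV_j\subset\cA^{L_j}$ be the set of initial words of elements of $\Omega_j$, and speak of the type and the gate type of a word in $\cV_j$.

To each $\omega\in\Omega_j$ we attach its \textbf{$j$-name}: the sequence whose term at time $t$ is $(\tau_j(T_j^i\omega),\,t-t_i)$, where $t_i\leq t<t_{i+1}$.

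\begin{lemma}\label{lem:names}
For each $j$, the number of words of length $n$ occurring in $j$-names has exponential growth rate at most
$$h(N)=\sum_{i\geq1}\frac{\log(N_i+1)}{N_i}.$$
\end{lemma}

\begin{proof}
This is trivial for $j=0$. For $j\geq1$, induction shows that $\tau_j(\omega)$ is determined by the cut times of levels $1,\dots,j$ in $[0,3(N_1+\dots+N_j)]\subset[0,4N_j]$. So a word of length $n$ in a $j$-name is determined by the cut times of these levels in a window of length $n+7N_j$. An interval of $N_i$ integers contains at most one cut time of level $i$. Hence there are at most $\prod_{i\leq j}(N_i+1)^{2+(n+7N_j)/N_i}$ possibilities.
\end{proof}

\section{The Towers}\label{sec:tubes}

In this section we construct a nested sequence on the manifold $M$ of Theorem \ref{thm:main}, with one tower of $\cC_j$ for each type of level $j$.

Put $K_j=e^{N_j}$. In the step from level $j$ to level $j+1$, a quantity is called \textbf{moderate} if it is at most $K_{j+1}^C$, where $C$ depends only on $d$. Sums and products of boundedly many moderate quantities are moderate.

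Fix $c=1/40$ and a smooth nonincreasing function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Fix also a smooth nondecreasing function $\eta:\R\to[-3,2]$ with $\eta(0)=0$, $\eta'(0)>0$, and
\begin{gather*}
	\eta(y)=-3\ \text{ for }y\leq-c,\qquad \eta(y)=2\ \text{ for }y\geq1,\\
	\eta(y)<y\ \text{ for }-3<y<0,\qquad \eta(y)>y\ \text{ for }0<y<2.
\end{gather*}
We call the third coordinate of a point $(x,y,z)\in\R^3$ its \textbf{height}.

\subsection{Gates}

Let $\rho=1/(20d)$. Choose affine maps $\alpha_1,\dots,\alpha_d$ of $\R$, with slope $\rho$, which take $[-10,10]$ to disjoint subintervals of $(-1,1)$. For a word $v=v_1\dots v_k$ put $\alpha_v=\alpha_{v_1}\circ\dots\circ\alpha_{v_k}$, and let $\alpha(\omega)=\lim_k\alpha_{\omega_0\dots\omega_k}(0)$. The Cantor set $C_*=\alpha(\Omega)\subset(-1,1)$ satisfies
\begin{equation}\label{eqn:cantor}
	C_*\cap\alpha_v([-10,10])=\alpha_v(C_*).
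\end{equation}

Assign to the words $u\in\cV_j$ the positions $x_u=100,200,\dots,100|\cV_j|$, in such a way that words of the same gate type are consecutive. Put
$$w_j=100(|\cV_j|+1),\qquad B_j=[-w_j,w_j]\times[-3,3]^2.$$
Define $\pi_j(u\omega)=x_u+\alpha(\omega)$ for $u\in\cV_j$, and let $C_j=\pi_j(\Omega_j)$.

Let $J_j$ be the union of the disjoint intervals $x_u+\alpha_v([-10,10])$, where $u\in\cV_j$ and $v$ is any word of length $n_j(u)$. For $x=x_u+\alpha_v(r)$ in such an interval, put
$$r_j(x)=r,\qquad g_j(x)=x_{u'}+r,$$
where $u'\in\cV_j$ consists of the last $L_j$ letters of $uv$. Then $g_j\pi_j=\pi_jT_j$, and $C_j$ is the set of points whose $g_j$-orbit stays in $J_j$.

Let $b=(0,-3,0)$. Define a smooth map $G_j:\R^3\to B_j$ by $G_j(x,y,z)=b$ if $x\notin J_j$, and otherwise, with $r=r_j(x)$, by
\begin{equation}\label{eqn:G}
	G_j(x,y,z)=\Bigl(\chi(|r|-1)\,\chi(1-y/c)\,g_j(x),\ \ -3+\chi(|r|)(\eta(y)+3),\ \ 0\Bigr).
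\end{equation}
Thus $G_j=b$ when $y\leq-c$, and $G_j=(g_j(x),\eta(y),0)$ when $|r|\leq1$ and $y\geq0$. Both $\|DG_j\|$ and $\|DG_{j+1}\|$ are moderate.

For a gate type $\gamma$ of level $j$, let $I_\gamma$ be the interval of points within distance $10$ of the convex hull of the positions of the words of gate type $\gamma$. The \textbf{gate} $\Gamma_\gamma$ and its enlargement are
$$\Gamma_\gamma=I_\gamma\times[-1,1]^2,\qquad \Gamma_\gamma^+=\bigl(I_\gamma+(-10,10)\bigr)\times(-2,2)^2.$$
The enlarged gates of level $j$ are disjoint subsets of $B_j$. If $\gamma=(\tau,\tau^+)$, we say that $\Gamma_\gamma$ is a gate \textbf{of} $\tau$.

The map on each gate will be changed infinitely often. The following properties will survive all the changes.

\begin{definition}\label{dfn:admissible}
A pair of points $(x,y,z)$, $(x',y',z')$ of $B_j$ is \textbf{$j$-admissible} if
\begin{enumerate}
	\item[(A1)] $|z'|\leq1/2$;
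	\item[(A2)] $y<0$ implies $y'<0$;
	\item[(A3)] $y'\geq0$ implies that $x\in J_j$, $|r_j(x)|\leq2$ and $x'=g_j(x)$;
	\item[(A4)] if $x\in C_j$ and $y\geq0$, then $y'\geq y$, with $y'=0$ when $y=0$.
\end{enumerate}
It is \textbf{repelling} if $y'<y$ in case $y<0$, and $y'>y$ in case $y>0$ and $x\in C_j$.
\end{definition}

It is immediate from \eqref{eqn:G} that $(p,G_jp)$ is $j$-admissible and repelling for every $p$ in an enlarged gate.

\subsection{Tubes}

For the rest of the construction fix $j$, and put $a=1/(10m_*)$. The \textbf{zones} are the intervals
$$\cZ_k=[z_k-a,z_k+a]\subset(0,\tfrac12),\qquad z_k=4a\,\iota(k),\qquad1\leq k\leq m_*.$$
Here $\iota(k)=k$, except that when $j=0$ and $k\leq N$ the number $\iota(k)-1$ is obtained by reversing the $\log_2N$ binary digits of $k-1$. The reason for this exception will appear in \S\ref{sec:finite}. The intervals between adjacent zones are called \textbf{gaps}.

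Let $\tau=(\tau_0,\dots,\tau_m)$ be a type of level $j+1$, and put $t_i=n(\tau_0)+\dots+n(\tau_{i-1})$. Given $U\in\cV_{j+1}$ of type $\tau$ and $0\leq i\leq m$, delete the first $t_i$ letters of $U$, and write what remains as $u_iv_i$ with $|u_i|=L_j$. Then $u_i\in\cV_j$, and $v_i$ is nonempty. For $i<m$ the gate type of $u_i$ is $(\tau_i,\tau_{i+1})$. Define
$$\xi_{U,i}(x)=x_{u_i}+\alpha_{v_i}(x-x_U).$$
For $i<m$ and $|x-x_U|\leq10$, the definitions give
\begin{equation}\label{eqn:xi}
	\xi_{U,i}(x)\in J_j,\qquad |r_j(\xi_{U,i}(x))|<1,\qquad g_j(\xi_{U,i}(x))=\xi_{U,i+1}(x).
\end{equation}
If $W$ is a word of length $n(\tau)$ and $U'$ consists of the last $L_{j+1}$ letters of $UW$, then $U'=u_mv_mW$, and so
\begin{equation}\label{eqn:xiend}
	\xi_{U,m}(x_U+\alpha_W(r))=\xi_{U',0}(x_{U'}+r).
\end{equation}

Now fix $i<m$ and the position $x_*$ of some word of gate type $(\tau_i,\tau_{i+1})$. In the following sums $U$ ranges over the words of type $\tau$; the length $|v_i|$ does not depend on $U$. Put $\chi_U(t)=\chi(|t-x_U|/10-1)$ and
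\begin{align*}
	\Xi(t)&=x_*+\sum_U\chi_U(t)\bigl(\xi_{U,i}(t)-x_*\bigr),\\
	\Lambda(t)&=\rho+\sum_U\chi_U(t)\bigl(\rho^{|v_i|}-\rho\bigr),\\
	\Delta_\tau(x)&=16\Bigl(1-\sum_U\chi(|x-x_U|-1)\Bigr).
\end{align*}
Thus $\Delta_\tau=0$ within distance $2$ of these points $x_U$, and $\Delta_\tau=16$ at distance $3$ or more from all of them. Let $\beta=a/(100w_{j+1}^2)$. Number the types of level $j+1$ from zero, and let $o_\tau$ be $20\beta w_{j+1}$ times the number of $\tau$. Define
\begin{multline*}
	\varphi_{\tau,i}(x,y,z)=\bigl(\Xi(x+z)-\Lambda(x+z)z,\\
	c(y-\Delta_\tau(x)),\ \ z_{m-i}+o_\tau+\beta(x+z)\bigr).
\end{multline*}
We call $\varphi_{\tau,i}(5B_{j+1})$ a \textbf{tube}, and a \textbf{last tube} if $i=m-1$. It climbs slowly through one zone, and dips into the half-space $y<0$ whenever it travels from one piece of the Cantor set to another.

\begin{lemma}\label{lem:tubes}
\begin{enumerate}
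	\item The map $\varphi_{\tau,i}$ is a diffeomorphism of $\R^3$, and $\|(D\varphi_{\tau,i})^{\pm1}\|$ is moderate on $5B_{j+1}$. On $[-1,1]^3$ it is affine, with linear part
	$$A^{(j)}(x,y,z)=(-\rho z,\ cy,\ \beta(x+z)),$$
	which is independent of $\tau$ and $i$.
	\item The tubes are pairwise disjoint. The tube $\varphi_{\tau,i}(5B_{j+1})$ lies in the interior of $\Gamma_{(\tau_i,\tau_{i+1})}$, at heights within $a/2$ of $z_{m-i}$.
	\item Let $(x,y,z)\in5B_{j+1}$ have image $(\bar x,\bar y,\bar z)$, with $\bar y\geq0$. Then $y\geq0$, and for some $U$ of type $\tau$ we have $|x-x_U|<3$ and $\bar x=\xi_{U,i}(x)$. If moreover $\bar x\in C_j$, then $x=\pi_{j+1}(\omega)$ for some $\omega$ of type $\tau$, and $\bar x=\pi_j(T_j^i\omega)$, $\bar y=cy$.
\end{enumerate}
\end{lemma}

\begin{proof}
The height of the image determines $x+z$. Its first coordinate then determines $z$, since $\Lambda>0$, and its second determines $y$. The entries of the derivative are moderate, and its determinant has absolute value $c\beta\Lambda(x+z)\geq c\beta\rho^{L_{j+1}}$. On $[-1,1]^3$ the functions $\Xi(x+z)$, $\Lambda(x+z)$ and $\Delta_\tau(x)$ are constant. This proves (1).

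On the support of $\chi_U$ we have $|\xi_{U,i}-x_{u_i}|\leq2$. On $5B_{j+1}$ we have $|\Lambda z|<1$, $|c(y-\Delta_\tau)|\leq31/40$ and $|\beta(x+z)|\leq6\beta w_{j+1}$. Finally $0\leq o_\tau\leq a/5$. This proves (2), since distinct tubes occupy disjoint ranges of height.

If $\bar y\geq0$, then $0\leq\Delta_\tau(x)\leq y\leq15$, so $|x-x_U|<3$ for some $U$. Then $\chi_U(x+z)=1$, and
$$\bar x=\xi_{U,i}(x+z)-\rho^{|v_i|}z=\xi_{U,i}(x).$$
The rest of (3) follows from \eqref{eqn:cantor}.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\gamma=(\tau,\tau^+)$ be a gate type of level $j+1$, let $q\in\Gamma_\gamma^+$, and suppose that $(q,q')$ is $(j+1)$-admissible. Put $p=\varphi_{\tau,m-1}(q)$ and $p'=\varphi_{\tau^+,0}(q')$. Then
\begin{enumerate}
	\item if the second coordinate of $p$ is negative, so is that of $q'$;
	\item $(p,p')$ is $j$-admissible;
	\item $(p,p')$ is repelling if $q'=G_{j+1}(q)$.
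\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=(x,y,z)$ and $q'=(x',y',z')$, and use bars for the coordinates of $p$ and $p'$. Note that $\bar y'\leq cy'$. Note also that if $x\in J_{j+1}$, then $x$ is within distance $1$ of the position of a word of gate type $\gamma$, so $\Delta_\tau(x)=0$.

If $\bar y<0$, then $y<0$ or $\Delta_\tau(x)>0$. In the first case $y'<0$ by (A2). In the second $x\notin J_{j+1}$, and $y'<0$ by (A3). This proves (1), and with it (A2) for $(p,p')$. Condition (A1) follows from Lemma \ref{lem:tubes}(2).

Suppose that $y'\geq0$, as is the case when $\bar y'\geq0$. By (A2) and (A3), $y\geq0$, $x=x_U+\alpha_W(r)$ with $|r|\leq2$, and $x'=x_{U'}+r$, where $U'$ has type $\tau^+$. So $\bar y=cy$ and $\bar y'=cy'$. By Lemma \ref{lem:tubes}(3), \eqref{eqn:xi} and \eqref{eqn:xiend},
$$g_j(\bar x)=\xi_{U,m}(x)=\xi_{U',0}(x')=\bar x',\qquad|r_j(\bar x)|<1.$$
This proves (A3). If $\bar x\in C_j$ and $\bar y\geq0$, then $x\in C_{j+1}$ and $y\geq0$. So $y'\geq y\geq0$, and (A4) follows from $\bar y=cy$, $\bar y'=cy'$.

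The same equalities give (3) when $\bar x\in C_j$ and $\bar y>0$. Suppose that $\bar y<0$. If $\Delta_\tau(x)=0$, then $y<0$ and $\bar y'\leq cy'<cy=\bar y$. If $\Delta_\tau(x)>0$, then $q'=b$ and $\bar y'=-19c<c(y-16)\leq\bar y$.
\end{proof}

\subsection{Heights}

We next prescribe how the heights will move over the Cantor set. Fix a smooth nondecreasing map $\vartheta$ of $[-a,a]$ to itself which is the identity on $[-a/2,a/2]$, is constant near each endpoint, and has derivative at most $2$. For $|e|\leq1/2$ define $\Theta(e,\cdot):\R\to[-\frac12,\frac12]$ on the zones by
$$\Theta(e,z)=e\ \text{ on }\cZ_1,\qquad \Theta(e,z)=z_{k-1}+\vartheta(z-z_k)\ \text{ on }\cZ_k,\quad k\geq2.$$
On each gap, interpolate monotonically between the two boundary values by means of a rescaled copy of $\chi$. Beyond the extreme zones, extend by constants. Then $\Theta$ is smooth, with moderate derivative.

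Let $\omega\in\Omega_j$. If $T_j\omega\in\Omega_{j+1}$ has type $\tau$, define $e(\omega)$ by
\begin{equation}\label{eqn:e}
	\varphi_{\tau,0}\bigl(\pi_{j+1}(T_j\omega),0,0\bigr)=\bigl(\pi_j(T_j\omega),\,0,\,e(\omega)\bigr).
\end{equation}
Otherwise put $e(\omega)=0$. Set
$$\Upsilon_\omega(z)=\begin{cases}e(\omega)&\text{if $\omega$ is synchronizing},\\ \Theta(e(\omega),z)&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{lem:height}
There is a smooth function $\Upsilon:\R^3\to[-\frac12,\frac12]$, with moderate derivative and with support in the interiors of the gates of level $j$, such that $\Upsilon(\pi_j\omega,0,z)=\Upsilon_\omega(z)$ for $\omega\in\Omega_j$ and $|z|\leq1/2$.
\end{lemma}

\begin{proof}
Consider a cylinder of $\Omega_j$ given by a word $uv$, with $u\in\cV_j$ and $|uv|=L_{j+1}+\bar n_j$, and write $x=x_u+\alpha_v(r)$. This word determines whether $\omega$ is synchronizing, and it determines the first $L_{j+1}$ letters of $T_j\omega$. So on the cylinder $e(\omega)$ is an affine function of $r=\alpha(\sigma^{|uv|}\omega)$. This affine function has slope at most $\beta$, and has values in $[-\frac12,\frac12]$ for $|r|\leq2$. Use it to extend the formula for $\Upsilon_\omega(z)$ to $|r|\leq2$, and multiply by
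$$\chi(|r|)\,\chi(3|y|-\tfrac12)\,\chi(3|z|-\tfrac12).$$
The functions obtained from different cylinders have disjoint supports, and $\Upsilon$ is their sum.
\end{proof}

\subsection{Rebuilding the gates}

Fix a smooth function $\chi^s:\R^3\to[0,1]$ with bounded derivative (independently of $j$), equal to $1$ on $4B_{j+1}$ and supported in the interior of $5B_{j+1}$. A point $\varphi_{\tau,i}(q)$ is called \textbf{straight} if $i<m-1$ and $\chi^s(q)=1$.

\begin{prop}\label{prop:rebuild}
There is a smooth map $G_j'$ from the union of the gates of level $j$ to $B_j$, with moderate derivative and equal to $G_j$ near the boundaries of the gates, such that the following hold.
\begin{enumerate}
	\item At a straight point, $G_j'(\varphi_{\tau,i}q)=\varphi_{\tau,i+1}(q)$. For each gate type $\gamma=(\tau,\tau^+)$ of level $j+1$,
	$$G_j'\circ\varphi_{\tau,m-1}=\varphi_{\tau^+,0}\circ G_{j+1}\quad\text{on }\Gamma_\gamma.$$
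	\item Each pair $(p,G_j'p)$ is $j$-admissible, and is repelling unless $p$ is straight.
	\item For $\omega\in\Omega_j$ and $|z|\leq1/2$,
	$$G_j'(\pi_j\omega,0,z)=\bigl(\pi_j(T_j\omega),\,0,\,\Upsilon_\omega(z)\bigr).$$
	\item Let $q=(x,y,z)\in B_{j+1}$ have $y<0$ and $|z|\leq1/2$, and lie in no gate of $\tau$. Then the second coordinate of $G_j'(\varphi_{\tau,m-1}q)$ is at most $-19c$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde G$ be $G_j$ with its third component replaced by $\Upsilon$. The pairs $(p,\tilde Gp)$ are admissible and repelling, and $\tilde G$ satisfies (3). We change $\tilde G$ only inside the tubes.

On a tube which is not a last tube, put
$$G_j'(\varphi_{\tau,i}q)=(1-\chi^s(q))\,\tilde G(\varphi_{\tau,i}q)+\chi^s(q)\,\varphi_{\tau,i+1}(q).$$
Write $\varphi_{\tau,i}(q)=(\bar x,\bar y,\bar z)$. The point $\varphi_{\tau,i+1}(q)$ has the same second coordinate $\bar y$. If $\bar y<0$, both points being averaged have negative second coordinate. If $\bar y\geq0$, then by Lemma \ref{lem:tubes}(3) and \eqref{eqn:xi} both have first coordinate $g_j(\bar x)$, where $|r_j(\bar x)|<1$, and their second coordinates are $\eta(\bar y)$ and $\bar y$. So (2) holds on this tube.

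In a last tube, for each gate type $\gamma=(\tau,\tau^+)$, define on $\varphi_{\tau,m-1}(\Gamma_\gamma^+)$ the map
$$G^*=\varphi_{\tau^+,0}\circ G_{j+1}\circ\varphi_{\tau,m-1}^{-1}.$$
By Lemma \ref{lem:transfer} its pairs are admissible and repelling. Choose smooth functions $\chi^{\rm in}$ and $\chi^{\rm out}$ with values in $[0,1]$, with uniformly bounded derivatives and supports in $\Gamma_\gamma^+$, such that $\chi^{\rm in}=1$ on $\Gamma_\gamma$ and $\chi^{\rm out}=1$ on the support of $\chi^{\rm in}$. At $\varphi_{\tau,m-1}(q)$, let $G_j'$ be the componentwise convex combination of $\tilde G$ and $G^*$ in which $G^*$ has weight $\chi^{\rm out}(q)$ in the second component and weight $\chi^{\rm in}(q)$ in the other two.

Conditions (A1), (A2), (A4) and the repelling property pass to such combinations. For (A3), suppose that the second component of $G_j'$ is nonnegative at $(\bar x,\bar y,\bar z)$. Then $\bar y\geq0$. So by Lemma \ref{lem:tubes}(3) and \eqref{eqn:xi}, $|r_j(\bar x)|<1$ and the first component of $\tilde G$ is $g_j(\bar x)$. If $\chi^{\rm in}(q)>0$, the second components of $G_j'$ and $G^*$ agree, so the first component of $G^*$ is $g_j(\bar x)$ as well. This proves (2). Statement (1) and the bound on the derivative are clear.

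In (3) only the height needs checking, and only at points of a tube. By Lemma \ref{lem:tubes}(3) such a point is $\varphi_{\tau,i}(\pi_{j+1}\hat\omega,0,\hat z)$, with $\hat\omega$ of type $\tau$ and $\omega=T_j^i\hat\omega$. If $i<m-1$, then $\omega$ is not synchronizing, by Lemma \ref{lem:cuts}(2). So $\Upsilon_\omega$ and $\varphi_{\tau,i+1}\varphi_{\tau,i}^{-1}$ both translate the height by $z_{m-i-1}-z_{m-i}$. If $i=m-1$, the height lies in $\cZ_1$, so $\Upsilon_\omega$ takes it to $e(\omega)$. By \eqref{eqn:e} so does $G^*$, because $T_j\omega=T_{j+1}\hat\omega$. Thus in each case the maps being combined agree at the point.

In (4), either $y<-1$, or $x$ lies in no interval $I_{(\tau,\tau^+)}$ and so $\Delta_\tau(x)=16$. In both cases $\varphi_{\tau,m-1}(q)$ has second coordinate at most $-c$, so the second component of $\tilde G$ there is $-3$. If $q$ lies in an enlarged gate of $\tau$, then $G_{j+1}(q)=b$, so the second component of $G^*$ is $-19c$. This proves (4).
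\end{proof}

\subsection{The nested sequence}

Since $\Sigma$ does not separate $M$, some smooth simple closed curve meets it once, transversely. In particular $[\Sigma]\neq0$. As $M$ is orientable, a neighborhood of this curve can be identified with $\R^2\times(\R/10\Z)$ so that it meets $\Sigma$ in $\R^2\times\{0\}$. We regard $B_0$ as a subset of this solid torus, and use a Riemannian metric on $M$ which is Euclidean near $B_0$. There is only one gate of level zero, $\Gamma_0=[90,110]\times[-1,1]^2$.

Choose a closed rectangle $\Pi\subset(99,101)\times(-2,2)$ containing $J_0\times[-c,\frac54]$ in its interior, and regard it as a subset of $\Sigma$. For $y\geq1$, the value $(x',y',0)$ of $G_0$ has $y'=2$, or $|x'-100|\geq1$, or $y'=-3$. So it lies in the open disc $\Sigma\setminus\Pi$. Identify this disc diffeomorphically with a vector space having origin $b$.

On the solid torus, define $F_0=G_0$ for $y\leq1$, and $F_0=\chi(4y-3)\,G_0$ for $y\geq1$, the product being taken in this vector space. Off the solid torus put $F_0=b$. The map $F_0:M\to\Sigma$ is smooth, and it equals $b$ unless $(x,y)\in J_0\times[-c,\frac54]$. The point $(100,0,0)$ has exactly $d$ preimages in $\Sigma$, and the Jacobian of $F_0|\Sigma$ at each of them is $\eta'(0)/\rho>0$. Hence
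\begin{equation}\label{eqn:degree}
	(F_0)_*[\Sigma]=d\,[\Sigma].
\end{equation}

We now construct smooth maps $F_j$ and embeddings $\psi_{\tau,l}:B_j\to M$ with disjoint images, one for each type $\tau$ of level $j$ and each $0\leq l<n(\tau)$. Writing $\psi_{\tau,\tp}=\psi_{\tau,n(\tau)-1}$, we require
\begin{equation}\label{eqn:psi}
\begin{aligned}
	F_j\circ\psi_{\tau,l}&=\psi_{\tau,l+1}&&\text{for }l<n(\tau)-1,\\
	F_j\circ\psi_{\tau,\tp}&=\psi_{\tau^+,0}\circ G_j&&\text{on each gate }\Gamma_{(\tau,\tau^+)}.
\end{aligned}
\end{equation}
At level zero the single embedding is the inclusion of $B_0$. Given level $j$, obtain $F_{j+1}$ from $F_j$ by replacing $G_j$ with $G_j'$ in \eqref{eqn:psi}. For a type $\tau=(\tau_0,\dots,\tau_m)$ of level $j+1$, put
\begin{equation}\label{eqn:stack}
	\psi_{\tau,t_i+l}=\psi_{\tau_i,l}\circ\varphi_{\tau,i},\qquad0\leq i<m,\quad0\leq l<n(\tau_i).
\end{equation}
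These embeddings have disjoint images by Lemma \ref{lem:tubes}(2), and \eqref{eqn:psi} holds at level $j+1$ by Proposition \ref{prop:rebuild}(1). Let $\cC_j$ be the castle with floors $\psi_{\tau,l}(B_j)$.

\begin{prop}\label{prop:nested}
The maps $F_j$ and the castles $\cC_j$ form a nested sequence with name entropy at most $h(N)$.
\end{prop}

\begin{proof}
The conditions of Definition \ref{dfn:nested} hold by construction. By \eqref{eqn:stack} and induction, the floors of the tower of type $\tau_J(\omega)$ run through the floors of $\cC_j$ in the order given by the $j$-name of $\omega$. Now apply Lemma \ref{lem:names}.
\end{proof}

\section{The Compression}\label{sec:compression}

We now shrink the floors. The point needing care is that the maps $G_j'$ have exponentially large derivatives. We compensate for this by making the bottom of each tower exponentially smaller than its top.

For a Euclidean norm $|\cdot|$ on $\R^3$ and $0<s\leq1$, define the \textbf{zoom}
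$$\zeta_s(p)=\bigl(s+(1-s)(1-\chi(|p|))\bigr)\,p.$$

\begin{lemma}\label{lem:zoom}
The zoom $\zeta_s$ is a diffeomorphism, equal to $s\cdot\mathrm{id}$ for $|p|\leq1$ and to the identity for $|p|\geq2$. In the corresponding operator norm, $\|D\zeta_s\|$ is bounded independently of $s$, and
$$\|D(\zeta_{s'}\circ\zeta_s^{-1})\|\leq s'/s\qquad\text{for }s\leq s'\leq1.$$
In particular $\|D\zeta_s^{-1}\|\leq1/s$.
\end{lemma}

\begin{proof}
We have $D\zeta_s(p)=sI+(1-s)E(p)$, where $E(p)$ is self-adjoint, nonnegative, bounded, and independent of $s$. For $e\geq0$, the ratio $(s'+(1-s')e)/(s+(1-s)e)$ is at most $s'/s$.
\end{proof}

\begin{prop}\label{prop:compression}
If $N$ is large enough, the nested sequence of Proposition \ref{prop:nested} has a compression whose limit is homotopic to $F_0$.
\end{prop}

\begin{proof}
Put $A_0=I$ and $A_{j+1}=A_jA^{(j)}$. Since the $N_j$ grow geometrically, $\|A_j^{\pm1}\|$ and $\|A_{j+1}^{\pm1}\|$ are moderate. We use parameters $0<\lambda_j<1$ for $j\geq1$, a parameter $\kappa_0\geq1$, and the numbers $\kappa_j=2^{-j}$ for $j\geq1$. The parameters are chosen in Step 3. No moderate bound below depends on them.

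\smallskip
\emph{Step 1: The construction.} We arrange inductively that each map
$$P_{\tau,l}=H_j\circ\psi_{\tau,l}:B_j\to B_0$$
is affine, with linear part a positive multiple of $A_j$, and that the multiple has the same value $e_j$ for all tops. We write the multiple for $P_{\tau,0}$ as $\theta(\tau)e_j$, and let $\theta_j$ be the maximum of $\theta(\tau)$ over the types of level $j$. At level zero take $H_0=\mathrm{id}$, so that $\theta_0=1$. In this proof, \emph{floors}, \emph{tops} and \emph{gates} of level $j$ mean the sets $P_{\tau,l}(B_j)$, $P_{\tau,\tp}(B_j)$ and $P_{\tau,\tp}(\Gamma_{(\tau,\tau^+)})$.

Suppose that $H_j$ is defined, and that
\begin{equation}\label{eqn:need1}
	\theta_j\leq\kappa_j.
\end{equation}
Write $B=B_{j+1}$ and $\lambda=\lambda_{j+1}$. Let $\zeta_s$ and $\zeta_s^*$ be the zooms for the norms given by
$$|(x,y,z)|_B^2=\tfrac13\bigl((x/w_{j+1})^2+(y/3)^2+(z/3)^2\bigr),\qquad|p|_*=2\|A_{j+1}^{-1}\|\,|A_{j+1}p|,$$
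respectively. Both norms are within a moderate factor of the standard one. The unit ball of the first contains $B$, and its double lies in the interior of $4B$. The ball $|p|_*\leq2$ lies in $[-1,1]^3$. We require that
\begin{equation}\label{eqn:need2}
	\lambda B\subset\{|p|_*\leq1\},
\end{equation}
which holds as soon as $1/\lambda$ exceeds a certain moderate quantity.

For a type $\tau=(\tau_0,\dots,\tau_m)$ of level $j+1$, define
$$s_{m-1}=1,\qquad s_i=s_{i+1}\,\theta(\tau_{i+1})/\kappa_j,\qquad\zeta_{\tau,i}=\zeta^*_{s_i}\circ\zeta_\lambda.$$
By \eqref{eqn:need1}, $s_i\leq s_{i+1}\leq1$. The diffeomorphism $\zeta_{\tau,i}$ is supported in $4B$, has moderate derivative, and equals $\lambda s_i\cdot\mathrm{id}$ on $B$.

Define a diffeomorphism $S$ of $M$ by
$$S\circ P_{\tau_i,l}\circ\varphi_{\tau,i}=P_{\tau_i,l}\circ\varphi_{\tau,i}\circ\zeta_{\tau,i}\quad\text{on }4B$$
for all $\tau,i,l$, and by the identity elsewhere. Put $H_{j+1}=S\circ H_j$. Condition (1) of Definition \ref{dfn:compression} holds. By \eqref{eqn:stack} and Lemma \ref{lem:tubes}(1), $P_{\tau,t_i+l}$ is affine with linear part a multiple of $A_{j+1}$, the multiple being $\lambda s_i$ times that of $P_{\tau_i,l}$. Hence $e_{j+1}=\lambda e_j$ and
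\begin{equation}\label{eqn:theta}
	\theta(\tau)=\theta(\tau_0)s_0=\kappa_j^{-(m-1)}\prod_{i=0}^{m-1}\theta(\tau_i).
\end{equation}
All the multiples are at most $\lambda$, so the floors of level $j+1$ have diameter at most a moderate multiple of $\lambda$.

\smallskip
\emph{Step 2: The estimates.} Let $Y_j$ be the union of the floors of level $j$. Call $p$ an \textbf{entry point} of level $j$ if $f_j(p)\in Y_j$ and $p$ lies in no floor of level $j$ other than a top. Let $E_j$ be the set of entry points; it contains the gates. Put
$$\delta_j=\sup_{E_j}\|Df_j\|.$$

We have $f_{j+1}=S\hat fS^{-1}$, where $\hat f=H_jF_{j+1}H_j^{-1}$. The map $\hat f$ equals $f_j$ outside the gates. On a gate it is $P_{\tau^+,0}\circ G_j'\circ P_{\tau,\tp}^{-1}$, so its derivative there is at most a moderate multiple of $\theta_j$.

On a floor of level $j$ which is not a top, $S$ commutes with $f_j$, so $f_{j+1}=f_j$. A point of such a floor which is mapped into a floor of level $j+1$ lies in the preceding floor of level $j+1$, and so is not in $E_{j+1}$. At any other point outside $E_j$ we have $f_{j+1}(p)=f_j(p)\notin Y_j$. Therefore
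\begin{equation}\label{eqn:entry}
	f_{j+1}=f_j\ \text{ outside }E_j,\qquad E_{j+1}\subset E_j.
\end{equation}
For $p\in E_j$, the points $f_j(p)$ and $f_{j+1}(p)$ lie in the same floor of level $j$. We estimate $Df_{j+1}(p)$ in two cases.

(a) Suppose that $p\in P_{\tau_i,\tp}\varphi_{\tau,i}(4B)$ with $i<m-1$. On this set
$$f_{j+1}=(P_{\tau_{i+1},0}\,\varphi_{\tau,i+1})\circ\zeta^*_{s_{i+1}}\circ(\zeta^*_{s_i})^{-1}\circ(P_{\tau_i,\tp}\,\varphi_{\tau,i})^{-1}.$$
Over the complement of the ball $|\cdot|_*\leq2$ this is $\hat f$, and the derivative is at most a moderate multiple of $\theta_j$. On the ball, the two charts in parentheses are affine, with linear parts $\theta(\tau_{i+1})e_jA_{j+1}$ and $e_jA_{j+1}$. So by the choice of $|\cdot|_*$ and Lemma \ref{lem:zoom},
$$\|Df_{j+1}\|\leq\theta(\tau_{i+1})\,s_{i+1}/s_i=\kappa_j.$$
The formula also shows that if $f_{j+1}(p)\in Y_{j+1}$, then $p$ lies in the floor $P_{\tau,t_{i+1}-1}(B)$, which is not a top. So $p\notin E_{j+1}$.

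(b) Suppose that $p\in E_j$ is not as in (a). If $p$ is not in a gate, then $\hat fS^{-1}=f_j$ near $p$. If $p$ is in a gate, then $\|DS^{-1}(p)\|$ is at most a moderate multiple of $1/\lambda$, because $s_{m-1}=1$. So $\|D(\hat fS^{-1})(p)\|$ is at most a moderate multiple of $\delta_j+\theta_j/\lambda$. Now $\|DS\|$ is moderate everywhere, and it is at most a moderate multiple of $\lambda$ on $S^{-1}(Y_{j+1})$.

Combining the two cases, we find a constant $C\geq1$, depending only on $d$, such that
\begin{align}
	\sup_M\|Df_{j+1}-Df_j\|&\leq\kappa_j+K_{j+1}^C\,(\delta_j+\theta_j/\lambda_{j+1}),\label{eqn:C1}\\
	\delta_{j+1}&\leq K_{j+1}^C\,(\lambda_{j+1}\delta_j+\theta_j).\label{eqn:delta}
\end{align}
The difference in \eqref{eqn:C1} is taken in the Euclidean coordinates near $B_0$, and is zero off the closure of $E_j$. We take $C$ so large that $K_{j+1}^C$ also bounds the moderate quantities in Step 1.

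\smallskip
\emph{Step 3: The parameters.} Choose
$$\lambda_j=K_j^{-13C},\qquad\log\kappa_0=2(260C+1).$$
Then \eqref{eqn:need2} holds, and \eqref{eqn:need1} holds for $j=0$. By \eqref{eqn:theta}, a type of level one has $\theta(\tau)=\kappa_0^{-(n(\tau)-1)}\leq\kappa_0^{-n(\tau)/2}$. For $j\geq1$, the number $m$ in \eqref{eqn:theta} is at most $n(\tau)/N_j$. So by induction, every type of level $j\geq1$ satisfies
$$\frac{-\log\theta(\tau)}{n(\tau)}\geq\frac{\log\kappa_0}2-\sum_{1\leq i<j}\frac{i\log2}{N_i}\geq260C.$$
Since $n(\tau)\geq N_{j+1}/10$, this gives
\begin{equation}\label{eqn:thetasmall}
	\theta_j\leq K_{j+1}^{-26C}\qquad(j\geq1).
\end{equation}
In particular \eqref{eqn:need1} holds at every step, and the construction continues indefinitely.

The map $F_0$ does not depend on $N$, so we may take $N$ so large that $\delta_0\leq K_1^C$. Then \eqref{eqn:delta} gives $\delta_1\leq2K_1^C\leq K_2^C$. If $j\geq1$ and $\delta_j\leq K_{j+1}^C$, then \eqref{eqn:delta} and \eqref{eqn:thetasmall} give $\delta_{j+1}\leq2K_{j+1}^{-11C}$. As $K_{j+2}=K_{j+1}^{10}$, this says that
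$$K_{j+2}^C\,\delta_{j+1}\leq2K_{j+1}^{-C},$$
and the estimate therefore holds for every $j\geq1$. So the right side of \eqref{eqn:C1} is summable.

The floors of level $j\geq1$ have diameter at most $K_j^{-12C}$, and this bounds the uniform distance from $f_j$ to $f_{j+1}$. Thus conditions (2) and (3) of Definition \ref{dfn:compression} hold. Condition (4) holds because the tops of level $j+1$ lie in the gates of level $j$, and $\delta_j\to0$.

Finally, by \eqref{eqn:entry} the limit $f$ equals $F_0$ outside $E_0=F_0^{-1}(B_0)$, and both maps send $E_0$ into the convex set $B_0$. So they are homotopic.
\end{proof}

\section{Orbits of Finite Depth}\label{sec:finite}

It remains to verify the second hypothesis of Theorem \ref{thm:criterion}. We return to the original coordinates, and to the map $F$ defined on $M\setminus X_\infty$.

For a point $p$ in a gate $\Gamma_{(\tau,\tau^+)}$ of level $j$ such that $\psi_{\tau,\tp}(p)$ has finite depth, define $R_j(p)\in B_j$ by
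$$F(\psi_{\tau,\tp}\,p)=\psi_{\tau^+,0}(R_jp).$$
Let $\cK_j$ be the union of the sets $\varphi_{\tau,i}(\Gamma_\gamma)$, where $\gamma=(\tau,\tau^+)$ ranges over the gate types of level $j+1$ and $0\leq i<m$. Let $\cK_j'$ be the part of this union with $i=m-1$.

\begin{remark}\label{rmk:return}
Outside $\cK_j'$ we have $R_j=G_j'$. On $\varphi_{\tau,m-1}(\Gamma_\gamma)\subset\cK_j'$ we have
$$R_j=\varphi_{\tau^+,0}\circ R_{j+1}\circ\varphi_{\tau,m-1}^{-1}.$$
For a point of finite depth this recursion terminates. So by Proposition \ref{prop:rebuild}(2) and Lemma \ref{lem:transfer}(2), every pair $(p,R_jp)$ is $j$-admissible.
\end{remark}

Throughout this section $\nu$ denotes an ergodic $R_j$-invariant probability measure, carried by the points of the gates of level $j$ at which $R_j$ is defined. We write $y$ for the second coordinate.

\begin{lemma}\label{lem:offplane}
Either $\nu(\cK_j)=1$, or $\nu$ is carried by $C_j\times\{0\}\times[-\frac12,\frac12]$.
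\end{lemma}

\begin{proof}
We first make an observation.

\smallskip
\emph{Claim. Suppose that $y<0$ almost everywhere, or that $y>0$ and $x\in C_j$ almost everywhere. If $y\circ R_j=y$ almost everywhere, then $\nu(\cK_j)=1$.}
\smallskip

Indeed, almost no pair $(p,R_jp)$ is then repelling. So by Proposition \ref{prop:rebuild}(2), almost every point is straight or lies in $\cK_j'$. The orbit of a straight point $\varphi_{\tau,i}(q)$ reaches $\varphi_{\tau,m-1}(q)$, which is not straight. Almost surely, then, this point lies in $\cK_j'$, so that $q$ lies in a gate of $\tau$ and $\varphi_{\tau,i}(q)\in\cK_j$. This proves the claim.

By (A2) the set $\{y<0\}$ is forward invariant, so its measure is $0$ or $1$. Suppose that it is $0$. By (A3), $x\in C_j$ almost everywhere. By (A4), $y\circ R_j\geq y$, so $y$ is almost everywhere constant. If the constant is positive, the claim applies. If it is zero, (A1) gives the second alternative of the lemma.

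Now suppose that $y<0$ almost everywhere. Outside $\cK_j'$ we have $y\circ R_j\leq y$, by Proposition \ref{prop:rebuild}. If $\nu(\cK_j)$ were zero, $y$ would be almost everywhere constant, and the claim would give a contradiction. So $\nu(\cK_j)>0$. By recurrence and ergodicity, it is enough to show that an orbit in $\{y<0\}$ which leaves $\cK_j$ never returns.

An orbit can leave $\cK_j$ only from $\cK_j'$. It then goes to a point $\varphi_{\tau,0}(q)$, where $q\in B_{j+1}$ lies in no gate of $\tau$. By Lemma \ref{lem:transfer}(1) and (A1), $q$ has negative second coordinate, and its height is at most $1/2$ in absolute value. The orbit passes through straight points to $\varphi_{\tau,m-1}(q)$, and at the next step $y\leq-19c$, by Proposition \ref{prop:rebuild}(4). But $y\geq-17c$ on $\cK_j$, and $y$ does not increase outside $\cK_j$. So the orbit does not return.
\end{proof}

\begin{lemma}\label{lem:onplane}
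If $\nu(\cK_j)<1$, then $h_\nu(R_j)\leq\log61$. If in addition $j=0$, then $h_\nu(R_0)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:offplane}, $\nu$ is carried by $C_j\times\{0\}\times[-\frac12,\frac12]$. The part of $\cK_j$ in this set is forward invariant, by Lemma \ref{lem:tubes}(3) and the admissibility of $R_{j+1}$. So $\nu(\cK_j)=0$, and almost everywhere
$$R_j(\pi_j\omega,0,z)=\bigl(\pi_j(T_j\omega),\,0,\,\Upsilon_\omega(z)\bigr).$$
Let $\nu_1$ be the distribution of $\omega$. It is ergodic for $T_j$.

If $\omega$ is synchronizing, the displayed point lies in $\cK_j$, by Lemma \ref{lem:cuts}(3) and \eqref{eqn:e}. So almost no $\omega$ is synchronizing, and by invariance almost no $\omega$ has a marker. After normalization, the measure $\sum_{t\geq0}\sigma^t_*(\nu_1|_{\{n_j>t\}})$ is an ergodic $\sigma$-invariant probability measure which gives $\cM$ measure zero. By Lemma \ref{lem:marker}(2), $\nu_1$ is carried by a periodic orbit.

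Thus $\nu$ lives on finitely many intervals, which are permuted by the maps $\Theta(e(\omega),\cdot)$. Each of these maps is monotone on every zone, on every gap, and on the two outer intervals. A set of points with a given itinerary of length $n$ through these pieces lies in an interval on which the first $n$ compositions are monotone. So it contains at most $1+n/\delta$ points which are $(n,\delta)$-separated. The entropy is therefore bounded by the growth rate of the number of itineraries. For $j\geq1$ there are $61$ pieces, which proves the first assertion in that case.

Let $j=0$. For $\omega$ without markers we have $n_1(T_0\omega)=N$, so $e(\omega)\in\cZ_N$. The outer intervals are mapped into zones, and an orbit which meets a zone reaches $\cZ_1$ and then enters $\cK_0$. So $\nu$ is carried by the compact set of orbits which stay in the closed gaps, and we need only count their itineraries.

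Each gap above the first $N$ zones is mapped below itself. The first $N$ zones are arranged as in a simple periodic orbit in the sense of Block \cite{Block}. Namely, for $2^\ell<N$, the zones $\cZ_k$ with $k\leq N$ in a given residue class modulo $2^\ell$ are adjacent. They fall into two classes modulo $2^{\ell+1}$, separated by one gap, which we say has \emph{order} $\ell$. All other gaps between zones of the class have higher order.

The map $\Theta(e(\omega),\cdot)$ sends $\cZ_k$ into $\cZ_{k-1}$, with indices modulo $N$. So it sends the gap of order $\ell$ of one class into the convex hull of another class modulo $2^\ell$. Along an itinerary, then, the order never decreases, and as long as it stays the same the next gap is determined. Hence the number of itineraries grows at most polynomially, and $h_\nu(R_0)=0$.
\end{proof}

\begin{prop}\label{prop:finite}
Every ergodic $F$-invariant probability measure $\mu$ on $M\setminus X_\infty$ satisfies $h_\mu(F)\leq(\log61)/N$.
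\end{prop}

\begin{proof}
Say that $\mu$ is \emph{carried by level} $j$ if it is carried by the union of the sets $\psi_{\tau,l}(\Gamma_{(\tau,\tau^+)})$ of level $j$. Since $\mu(X_\infty)=0$, it is not carried by every level.

We first consider level zero. We have $F=F_0$ outside $\Gamma_0$, and the image of $F$ lies in $\Sigma\cup(B_0\cap\{|z|\leq\frac12\})$. A point of this set outside $\Gamma_0$ either is mapped to the fixed point $b$, or has $(x,y)\in J_0\times(1,\frac54]$. A point of the second kind is mapped into $\Sigma\setminus\Pi$, and from there into $\{y<0\}$, by (A2), (A3) and the definition of $F_0$. The set $\{y<0\}$ is forward invariant, so points of the second kind have measure zero. Thus either $\mu$ is the point mass at $b$, or $\mu$ is carried by level zero.

In the latter case choose $j$ such that $\mu$ is carried by level $j$ but not by level $j+1$. Then $(F,\mu)$ is a tower, with heights $n(\tau)$, over an ergodic system $(R_j,\nu)$. By \eqref{eqn:stack}, $\nu(\cK_j)=1$ would imply that $\mu$ is carried by level $j+1$. So Lemma \ref{lem:onplane} applies. By Abramov's formula, $h_\mu(F)=0$ if $j=0$, and $h_\mu(F)\leq(\log61)/N_j$ if $j\geq1$.
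\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

We now collect the results of \S\S\ref{sec:tubes}--\ref{sec:finite} and apply Theorem \ref{thm:criterion}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sum $h(N)$ of Lemma \ref{lem:names} tends to zero as $N\to\infty$. Choose a power $N$ of $2$, large enough for Proposition \ref{prop:compression}, such that
$$h=\max\bigl\{h(N),\ (\log61)/N\bigr\}<\eps.$$
The nested sequence of Proposition \ref{prop:nested} has name entropy at most $h$. By Proposition \ref{prop:finite}, its ergodic measures of finite depth have entropy at most $h$. By Proposition \ref{prop:compression}, it has a compression whose limit is a $C^1$ map $f$ homotopic to $F_0$. Theorem \ref{thm:criterion} gives $\ent{f}\leq h<\eps$, and \eqref{eqn:degree} gives $f_*[\Sigma]=d\,[\Sigma]\neq0$.
\end{proof}

\end{document}
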